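\documentclass[11pt,reqno,letterpaper]{amsart}
\usepackage{amsmath,amssymb,times,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\emm}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\TV}[1]{\left\|#1\right\|_{\mathrm{TV}}}

\begin{document}

\title{Posterior Sampling and Optimal Decoding for LDPC Codes at Constant Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the problem of sampling a sparse random error conditioned on local observations of it, such as the syndrome of a classical or quantum LDPC code. This is the computational core of maximum-likelihood decoding, which for quantum codes is \#P-hard in the worst case. Efficient algorithms with optimality guarantees have relied on special structure, such as planarity or a reduction to matchings.

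We show that no structure is needed beyond a bound $\Delta$ on the degree. If errors occur at rate $p<(2\emm\Delta)^{-2}$, then for arbitrary local observations the posterior can be sampled in time $\mathrm{poly}(n,1/\eps)$ with expected total variation error $\eps$. The same holds for every random spin system whose samples are $p$-sparse after averaging over the instance. In this generality the condition is optimal up to an absolute constant factor, unless $\mathrm{NP}=\mathrm{RP}$. The algorithm solves a local linear program. Its error is linear in the Gibbs distribution, so it can be bounded in the planted model.

At smaller constant rates, we sample the posterior given a syndrome exactly, in expected time $O(n^{1+\gamma})$, where $\gamma\to0$ as $p\to0$. It follows that every quantum LDPC code has an expected polynomial-time decoder whose logical error probability is at most $1+\eps$ times the best possible, however small the latter is.
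\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In many inference problems, a few variables deviate from a default value and we see only local consequences of these deviations. The main example in this paper is the decoding of low-density parity-check (LDPC) codes.

Let $G=(V,E)$ be an $n$-vertex graph of maximum degree at most $\Delta$, and let $\Sigma=\{0,\hdots,q-1\}$, where $0$ stands for ``no error''. An \emph{inference problem of rate $p$} on $G$ consists of a hidden configuration $X\in\Sigma^V$ and observations $Y=(Y_C)_C$, indexed by cliques $C$ of $G$. The coordinates $X_v$ are independent, with known laws $\pi_v$ that satisfy $\pi_v(0)\geq 1-p$. Given $X$, the observations are independent, and $Y_C$ has a known law that depends only on $X_C$. The observations are \emph{deterministic} if each $Y_C$ is a function of $X_C$. The task is to sample from the posterior $\mu_Y=\Pr(X\in\cdot\mid Y)$.

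Consider for example a stabiliser code whose generators have weight at most $k$, with each qubit in at most $d$ generators. Here $\Sigma$ is the set of four Pauli operators, $Y$ is the syndrome, and $\Delta\leq d(k-1)$. Errors that differ by a stabiliser are equivalent, so the optimal decoder outputs the \emph{coset} of largest posterior probability \cite{DKLP}. Faulty measurements fit the same description, with the faults treated as further variables.

In the worst case these problems are hard. Finding a most likely error is NP-hard \cite{BMT}. Finding a most likely coset is \#P-hard \cite{IP}, even for the surface code with qubit-dependent noise \cite{FM}. On the positive side, Bravyi, Suchara and Vargo \cite{BSV} used planarity to decode the surface code optimally under independent bit and phase flips. More generally, when each error flips at most two checks, the problem reduces to counting weighted perfect matchings, for which an approximation scheme was recently announced \cite{OAI}. Neither approach covers the surface code under depolarising noise, where \cite{BSV} use a tensor-network approximation that has no accuracy guarantee.

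A second line of work asks only that the decoder succeed with high probability. Kovalev and Pryadko \cite{KP} and Gottesman \cite{Got} showed that minimum-weight decoding does so at rates up to order $\Delta^{-2}$, for all LDPC codes of polynomially growing distance. Efficient decoders with a threshold were then obtained from geometric locality \cite{BH} and from expansion \cite{FGL}, among other assumptions. Such results do not give posterior probabilities, and they do not compare the failure probability with the optimal one.

The usual sampling methods do not apply directly to $\mu_Y$. The observations may be hard constraints, so Glauber dynamics need not be irreducible, and even finding one consistent configuration is a nontrivial task. A boundary condition can force a long string of errors, so correlations do not decay under worst-case conditioning. Finally, an expansion around the true error has some large weights, and the true error is unknown.

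\subsection{Results}
We show that it suffices to have sparsity on average over the instance. A \emph{spin system} on $G$ is a family of functions $\phi_C:\Sigma^C\to\mathbb{Q}_{\geq0}$, one for each clique $C$ (including single vertices), such that $Z=\sum_{x}\prod_C\phi_C(x_C)$ is positive. Its Gibbs distribution is $\mu(x)=\prod_C\phi_C(x_C)/Z$.

\begin{definition}\label{def:sparse}
A random spin system on a fixed graph $G$, with Gibbs distribution $\mu$, is \emph{$p$-sparse} if
\[\Ex\big[\mu(x_v\neq0\mbox{ for all }v\in S)\big]\leq p^{|S|}\quad\mbox{for every }S\subseteq V.\]
\end{definition}

The posterior of any inference problem of rate $p$ is $p$-sparse (Lemma~\ref{lem:planting}). In the next theorem, the algorithm is given $G$ and one instance of the system. It needs no other information about the distribution of instances.

\begin{theorem}\label{thm:main1}
Let $q,\Delta\geq2$ be integers and let $0<p<(2\emm\Delta)^{-2}$. There is a randomised algorithm with running time $\mathrm{poly}(n,1/\eps)$ such that the following holds for every $p$-sparse random spin system on an $n$-vertex graph of maximum degree at most $\Delta$, and every $\eps\in(0,1)$.

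The algorithm outputs a configuration whose law $\hat\mu$, given the instance, satisfies $\Ex\TV{\hat\mu-\mu}\leq\eps$. It also outputs a number $\hat Z$ such that $|\hat Z/Z-1|\leq\eps$ with probability at least $1-\eps$ over the instance and the algorithm.
\end{theorem}

The dependence on $\Delta$ is the best possible.

\begin{theorem}\label{thm:hard}
Let $q=2$, $\Delta\geq12$ and $p\geq144/\Delta^2$. Unless $\mathrm{NP}=\mathrm{RP}$, there is no polynomial-time sampler as in Theorem~\ref{thm:main1}, even for $\eps=1/2$.
\end{theorem}

For a good code the optimal failure probability is far below $1/\mathrm{poly}(n)$, so the error in Theorem~\ref{thm:main1} would dominate it. At smaller constant rates we can remove this error entirely.

\begin{theorem}\label{thm:main2}
For integers $q,\Delta\geq2$ and real $\gamma\in(0,1]$, there is $p_0=p_0(q,\Delta,\gamma)>0$ such that the following holds for inference problems of rate $p\leq p_0$ with deterministic observations.

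There is an algorithm whose output has law exactly $\mu_Y$, for every possible value of $Y$. Its expected running time, over $Y$ and its own randomness, is $O(n^{1+\gamma})$.
\end{theorem}

For the application to decoding, let $\lambda$ be any polynomial-time computable function on $\Sigma^V$. For a stabiliser code, $\lambda(x)$ is a canonical representative of the coset of $x$, found by Gaussian elimination. A decoder sees $Y$, and it fails if it does not output $\lambda(X)$. The least possible failure probability, with no limit on computation, is
\[P^*=\Ex\big[1-\max\nolimits_c\mu_Y(\lambda(x)=c)\big].\]

\begin{corollary}\label{cor:decode}
Fix integers $q,\Delta\geq2$ and a rate $p$. The following hold for every inference problem of rate $p$ and every $\eps\in(0,1)$.
\begin{enumerate}[(i)]
\item If $p<(2\emm\Delta)^{-2}$, there is a decoder with running time $\mathrm{poly}(n,1/\eps)$ and failure probability at most $P^*+\eps$.
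\item If $p\leq p_0(q,\Delta,1)$ and the observations are deterministic, there is a decoder with expected running time $\mathrm{poly}(n,1/\eps)$ and failure probability at most $(1+\eps)P^*$.
\end{enumerate}
\end{corollary}

This covers every classical or quantum LDPC code, with no assumption on its distance, dimension, geometry or expansion.

\subsection{Proof outline}
We estimate the marginal at a vertex $v$ by a linear program. Its variables are local distributions on the neighbourhoods of the connected sets of size $O(\log n)$ that contain $v$. There are polynomially many such sets, even when balls in $G$ grow exponentially. We require the local distributions to be consistent and to satisfy the Gibbs equations. These constraints alone may have solutions far from $\mu$, for instance a long string of errors through $v$. We therefore minimise a linear objective $T$, the expected number of large connected sets on which at least half of the spins are nonzero.

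In Section~\ref{sec:marginal} we show that the resulting error is at most $2T(\mu)$. We explore the disagreements at $v$ between a ``sample'' from the optimal solution and an independent sample from $\mu$. If the exploration closes up, the two samples can be exchanged, and their contributions to the error cancel. If it does not, one of them is dense on a large connected set, and this is charged to $T$.

The bound $2T(\mu)$ is linear in $\mu$. Its average is therefore unchanged when we condition on the observations or on the spins sampled so far. We can thus evaluate it on the planted error, where a union bound suffices.

For exact sampling we need error bounds that the algorithm can verify. We first use the approximate sampler to find one consistent configuration $w$ that passes a local test. In Section~\ref{sec:exact}, a Peierls argument around $w$ turns this test into a deterministic bound on $T$. We then sample the clusters of disagreement with $w$ one at a time, computing probabilities only to the precision that each random choice requires.

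\subsection{Further discussion}
Several ingredients come from earlier work. Exchanging the disagreement cluster of two independent samples is the argument behind van den Berg's uniqueness criterion \cite{vdB}. The union bound over half-occupied connected sets, and with it the constant $(2\emm\Delta)^{-2}$, is from \cite{KP,Got}. Linear programs of logarithmic depth were introduced to approximate counting by Moitra \cite{Moitra}; see also \cite{CFGZZ}. There, the program encodes a coupling that is controlled under all the relevant conditionings. Linear programs built from the Gibbs equations appear in the lattice bootstrap \cite{Boot,FF}. Very recently, Galanis and \v{S}tefankovi\v{c} \cite{GS} used equilibrium disagreements to analyse low-temperature Glauber dynamics from suitable initial states. The new steps here are to minimise $T$ and to run the exchange argument against the optimal solution. This removes the need for an initial state and for any bound under worst-case conditioning.

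Our results also apply to the $\pm J$ Ising model on a box in $\mathbb{Z}^d$ along the Nishimori line \cite{Nish}, where each coupling is negative with probability $p$ and $\emm^{-2\beta}=p/(1-p)$. Let $X$ be the set of negative edges and let $Y$ record its parity around each unit square, so that $\Delta\leq6(d-1)$. The unit squares generate the cycle space, so the unsatisfied edges of a Gibbs sample have law $\mu_Y$. They determine the spins up to a global flip. Theorem~\ref{thm:main2} therefore gives an exact sampler for small $p$, in every dimension.

We do not reach the information-theoretic threshold of any particular code, and we have not optimised $p_0$ or the exponents in the running times. Also, the instances in Theorem~\ref{thm:hard} are not posteriors of independent errors. We do not know whether $\Delta^{-2}$ is the right order in that special case.

\section{Preliminaries}\label{sec:prelims}

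\subsection{Conventions}
The numbers in the input are rationals with at most $b$ bits, and our running times omit a factor $\mathrm{poly}(b)$. As usual, we allow an algorithm to draw from an explicitly listed rational distribution. Conditioning a spin system on the values of some vertices gives another spin system on the same graph, since it only changes single-vertex factors.

\subsection{Connected sets}
For $K\subseteq V$, let $\partial K$ be the set of vertices outside $K$ that have a neighbour in $K$, and let $\bar K=K\cup\partial K$. Every clique that meets $K$ lies in $\bar K$. We call $K$ connected if $G[K]$ is connected.

\begin{lemma}[{see, e.g., \cite[Lemma 2.1]{BCKL}}]\label{lem:count}
For every $v\in V$ and $k\geq1$, at most $(\emm\Delta)^{k-1}$ connected sets of size $k$ contain $v$.
\end{lemma}

A connected set of size $k$ is the vertex set of a walk with $2k-1$ vertices, obtained by traversing a spanning tree. In particular, the sets in Lemma~\ref{lem:count} can be listed in time $\Delta^{O(k)}$.

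\subsection{Planting}
The only property of posteriors that we need is the following standard one, often called the Nishimori identity.

\begin{lemma}\label{lem:planting}
In an inference problem of rate $p$, draw $Y$ and then draw $X'\sim\mu_Y$. Then $(X',Y)$ has the same law as $(X,Y)$. Moreover, $\mu_Y$ is the Gibbs distribution of a $p$-sparse random spin system on $G$.
\end{lemma}
\begin{proof}
The first claim is the definition of a conditional law. By Bayes' rule, $\mu_y(x)$ is proportional to $\prod_v\pi_v(x_v)\prod_C\Pr(Y_C=y_C\mid X_C=x_C)$, so it comes from a spin system. The expectation in Definition~\ref{def:sparse} equals $\Pr(X_v\neq0\mbox{ for all }v\in S)\leq p^{|S|}$.
\end{proof}

\section{Sampling via local marginal estimates}\label{sec:sampling}

\subsection{Approximate sampling}
Fix a \emph{reference configuration} $w\in\Sigma^V$, which need not have positive probability. Fix also a nonempty connected set $W$ and an integer $L\geq1$. Let $\cK$ be the family of connected sets $K\supseteq W$ with $|K\setminus W|\leq L$, and let $\cK^*$ consist of those with $|K\setminus W|=L$. For $K\in\cK^*$, let $B_K$ be the event that a configuration differs from $w$ on at least $L/2$ vertices of $K\setminus W$. Define
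\begin{equation}\label{eq:T}
T^{w}_{W,L}(\mu)=\sum_{K\in\cK^*}\mu(B_K).
\end{equation}
Our main technical result is the following. It holds for every spin system, and it is proved in Section~\ref{sec:marginal}.

\begin{theorem}\label{thm:marginal}
There is a constant $A_0=A_0(q,\Delta)$ and a deterministic algorithm with the following property. Given a spin system with Gibbs distribution $\mu$, together with $w,W,L$ as above, it runs in time $A_0^{|W|+L}$ and outputs a distribution on $\Sigma^W$ within total variation distance $2T^w_{W,L}(\mu)$ of the marginal of $\mu$ on $W$.
\end{theorem}

Order the vertices as $v_1,\hdots,v_n$. The algorithm $\textsc{Sample}(L)$ assigns their values in turn. At step $i$, it conditions the system on the values already chosen and applies Theorem~\ref{thm:marginal} with $W=\{v_i\}$ and $w=\mathbf{0}$. It then draws the value of $v_i$ from the resulting distribution. If the earlier values have probability zero under $\mu$, the subroutine may fail to return a distribution, in which case we use the value $0$.

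\begin{lemma}\label{lem:sample}
For every $p$-sparse random spin system and every $L\geq1$, the law $\hat\mu$ of the output of $\textsc{Sample}(L)$ satisfies $\Ex\TV{\hat\mu-\mu}\leq2n\eta^L$, where $\eta=2\emm\Delta\sqrt p$.
\end{lemma}
\begin{proof}
Write $T_i=T^{\mathbf{0}}_{\{v_i\},L}$, and fix the instance. For $x\sim\mu$, let $\mu^{x,i}$ be $\mu$ conditioned on the values of $x$ at $v_1,\hdots,v_{i-1}$. Couple the algorithm with $x$ one vertex at a time, optimally for as long as they agree. By Theorem~\ref{thm:marginal}, the first disagreement occurs at step $i$ with probability at most $2\,\Ex_{x\sim\mu}[T_i(\mu^{x,i})]$. Now $T_i$ is linear and $\Ex_{x\sim\mu}[\mu^{x,i}]=\mu$, so
\[\TV{\hat\mu-\mu}\leq2\sum_{i=1}^nT_i(\mu).\]
Next, average over the instance. By Lemma~\ref{lem:count}, the sum \eqref{eq:T} for $T_i$ has at most $(\emm\Delta)^L$ terms. A union bound over the subsets of $K\setminus\{v_i\}$ of size $\lceil L/2\rceil$ gives $\Ex[\mu(B_K)]\leq2^Lp^{L/2}$. Hence $\Ex[T_i(\mu)]\leq\eta^L$.
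\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
By assumption $\eta<1$. Choose $L=O(\log(2n/\eps))$ with $2n\eta^L\leq\eps^2/2$, and let $\hat x$ be the output of $\textsc{Sample}(L)$. The running time is $\mathrm{poly}(n,1/\eps)$, and Lemma~\ref{lem:sample} gives the first claim.

The algorithm knows $\hat\mu(\hat x)$, which is the product of the probabilities of its $n$ choices. Set $\hat Z=\prod_C\phi_C(\hat x_C)/\hat\mu(\hat x)$, so that $\hat Z/Z=\mu(\hat x)/\hat\mu(\hat x)$. Then $\Ex|\hat Z/Z-1|\leq2\,\Ex\TV{\hat\mu-\mu}\leq\eps^2$. The second claim follows from Markov's inequality.
\end{proof}

\subsection{Exact sampling}\label{sec:exactsetup}
Now suppose that the observations are deterministic. Then $\mu=\mu_Y$ is proportional to $\prod_v\pi_v(x_v)$ on the configurations $x$ that are consistent with $Y$, and is zero elsewhere. Let $s\in(0,1/2)$ be a small rational constant, and put
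\[\theta=s^{16},\qquad p_0=\theta/2.\]
Assume that the rate is at most $p_0$. For a configuration $w$ with $\mu(w)>0$, define
\[r_v=\frac{1-\pi_v(w_v)}{\pi_v(w_v)},\qquad R_v=\max\{1,r_v/\theta\},\qquad R(K)=\prod_{v\in K}R_v.\]
If $w_v=0$ then $r_v\leq p_0/(1-p_0)\leq\theta$, so $R_v=1$. Thus $R(K)$ measures how unlikely the errors of $w$ in $K$ are.

\begin{definition}
A configuration $w$ is an \emph{$\ell$-witness} if $\mu(w)>0$ and $R(K)\leq s^{-\ell}$ for every connected set $K$ with $|K|\leq\ell$.
\end{definition}

This property can be checked in time $O(n\Delta^{O(\ell)})$. The next theorem holds for each fixed $Y$, and it is proved in Section~\ref{sec:exact}.

\begin{theorem}\label{thm:exact}
There are constants $A_1$ and $s_1>0$, depending only on $q$ and $\Delta$, such that the following holds for $s\leq s_1$. Given $Y$, $\ell$ and an $\ell$-witness, we can sample exactly from $\mu_Y$ in expected time $O(nA_1^\ell)$.
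\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
For $\ell=1,2,\hdots$, run $\textsc{Sample}(\ell)$ and test whether its output is an $\ell$-witness. At the first success, say $\ell=\ell^*$, apply Theorem~\ref{thm:exact} with fresh randomness. The output has law $\mu_Y$ provided that $\ell^*$ is finite, so it remains to bound $\ell^*$.

Consider first the planted configuration $w=X$. It satisfies $\mu_Y(X)>0$, and the variables $R_v$ are independent. If $X_v=a\neq0$ then $R_v\leq1/(\theta\pi_v(a))$. By Cauchy--Schwarz,
\[\Ex\big[R_v^{1/2}\big]\leq1+\sum_{a\neq0}\sqrt{\pi_v(a)/\theta}\leq1+\sqrt q.\]
So for $|K|\leq\ell$, Markov's inequality gives $\Pr(R(K)>s^{-\ell})\leq(1+\sqrt q)^\ell s^{\ell/2}$. There are at most $n(\emm\Delta)^\ell$ connected sets of size at most $\ell$. Hence $X$ fails to be an $\ell$-witness with probability at most $n\rho^\ell$, where $\rho=\emm\Delta(1+\sqrt q)\sqrt s$.

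By Lemma~\ref{lem:planting}, the same bound holds for a sample from $\mu_Y$. Since $2\emm\Delta\sqrt{p_0}\leq\rho$, Lemma~\ref{lem:sample} now gives
\[\Pr(\ell^*>\ell)\leq3n\rho^\ell.\]
In particular, if $\rho<1$ then $\ell^*$ is almost surely finite for every possible $Y$. Given $Y$ and $\ell^*$, the expected running time is $O(nA^{\ell^*})$, for a constant $A=A(q,\Delta)\geq2$ that does not depend on $s$. Choose $s\leq s_1$ so that $A\rho^\gamma\leq1/2$. Using $\min\{1,t\}\leq t^\gamma$, we obtain
\[\Ex\big[A^{\ell^*}\big]\leq\sum_{\ell\geq1}A^\ell\big(3n\rho^{\ell-1}\big)^\gamma=O(n^\gamma).\qedhere\]
\end{proof}

Corollary~\ref{cor:decode} follows by taking a plurality vote among independent samples. The calculation is in Appendix~\ref{sec:appendix}.

\section{Proof of the marginal estimate}\label{sec:marginal}

Fix the spin system and $w,W,L$. For $K\in\cK$, let $\mu_K$ be the marginal of $\mu$ on $\bar K$. For $\alpha\in\Sigma^{\bar K}$, let
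\[\Phi_K(\alpha)=\prod_{C:\,C\cap K\neq\emptyset}\phi_C(\alpha_C).\]
The other factors do not involve $K$. So there is a function $c_K$ on $\Sigma^{\partial K}$ such that
\begin{equation}\label{eq:markov}
\mu_K(\alpha)=\Phi_K(\alpha)\,c_K(\alpha_{\partial K}).
\end{equation}

\begin{definition}\label{def:local}
A \emph{local solution} is a family $\nu=(\nu_K)_{K\in\cK}$, where $\nu_K$ is a probability distribution on $\Sigma^{\bar K}$, such that
\begin{enumerate}[(i)]
\item $\nu_K$ is the marginal of $\nu_{K'}$ on $\bar K$ whenever $K\subseteq K'$, and
\item $\nu_K(\alpha)\Phi_K(\beta)=\nu_K(\beta)\Phi_K(\alpha)$ whenever $\alpha,\beta\in\Sigma^{\bar K}$ agree on $\partial K$.
\end{enumerate}
Its \emph{cost} is $T(\nu)=\sum_{K\in\cK^*}\nu_K(B_K)$.
\end{definition}

By \eqref{eq:markov}, the family $(\mu_K)$ is a local solution. Its cost is $T(\mu):=T^w_{W,L}(\mu)$. A general local solution need not come from any distribution on $\Sigma^V$, so we carry out the exchange argument on a decision tree.

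\begin{lemma}\label{lem:swap}
For every local solution $\nu$ and every $F\subseteq\Sigma^W$,
\[\big|\nu_W(\alpha_W\in F)-\mu(x_W\in F)\big|\leq T(\nu)+T(\mu).\]
\end{lemma}
\begin{proof}
Fix an order on $V$. We build a rooted forest whose nodes are triples $(K,\alpha,\beta)$ with $K\in\cK$ and $\alpha,\beta\in\Sigma^{\bar K}$. The roots are all the triples with $K=W$. A node is treated as follows.
\begin{enumerate}[(1)]
\item If $\alpha$ and $\beta$ agree on $\partial K$, the node is a \emph{closed leaf}.
\item Otherwise, if $K\in\cK^*$, it is an \emph{open leaf}.
\item Otherwise, let $u$ be the first vertex of $\partial K$ with $\alpha_u\neq\beta_u$. The children of the node are all the triples $(K\cup\{u\},\alpha',\beta')$ in which $\alpha'$ extends $\alpha$ and $\beta'$ extends $\beta$.
\end{enumerate}
The path from a root to a node can be recovered from $\alpha$ and $\beta$, so each triple occurs at most once in the forest. At every node, $\alpha$ and $\beta$ differ at all vertices of $K\setminus W$.

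Give the node $(K,\alpha,\beta)$ the weight $\nu_K(\alpha)\mu_K(\beta)$. By Definition~\ref{def:local}(i), applied to both $\nu$ and $\mu$, the weight of an internal node is the sum of the weights of its children. A child has the same $\alpha_W$ and $\beta_W$ as its parent. Passing from the roots to the leaves, we get
\begin{equation}\label{eq:leaves}
\nu_W(\alpha_W\in F)-\mu(x_W\in F)=\sum_{\text{leaves }(K,\alpha,\beta)}\nu_K(\alpha)\mu_K(\beta)\big(\mathbf{1}\{\alpha_W\in F\}-\mathbf{1}\{\beta_W\in F\}\big).
\end{equation}

The rules are symmetric in $\alpha$ and $\beta$. So if $(K,\alpha,\beta)$ is a closed leaf, then so is $(K,\beta,\alpha)$. These two leaves have the same weight. Indeed, let $c=c_K(\alpha_{\partial K})=c_K(\beta_{\partial K})$. Then \eqref{eq:markov} and Definition~\ref{def:local}(ii) give
\[\nu_K(\alpha)\mu_K(\beta)=c\,\nu_K(\alpha)\Phi_K(\beta)=c\,\nu_K(\beta)\Phi_K(\alpha)=\nu_K(\beta)\mu_K(\alpha).\]
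Hence the closed leaves contribute zero in total to \eqref{eq:leaves}.

At an open leaf, $\alpha$ and $\beta$ differ at each of the $L$ vertices of $K\setminus W$. At each such vertex at least one of them differs from $w$, so $B_K$ holds for $\alpha$ or for $\beta$. The total weight of the open leaves is therefore at most $\sum_{K\in\cK^*}\big(\nu_K(B_K)+\mu_K(B_K)\big)=T(\nu)+T(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marginal}]
Compute a local solution $\nu$ of minimum cost, and output the marginal of $\nu_W$ on $W$. Since $(\mu_K)$ is a local solution, $T(\nu)\leq T(\mu)$. So Lemma~\ref{lem:swap} bounds the error by $2T(\mu)$.

The constraints and the cost are linear in $\nu$. With $m=|W|+L$, we have $|\cK|\leq(\emm\Delta)^m$ and $|\bar K|\leq(\Delta+1)m$ for all $K\in\cK$. Each coefficient $\Phi_K(\alpha)$ is a product of at most $2^\Delta m$ input numbers. The linear program can thus be written down in time $\emm^{O(m)}$, and it can be solved exactly in time polynomial in its size \cite{Schrijver}.
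\end{proof}

\section{Proof of exact sampling from a witness}\label{sec:exact}

We use the notation of Section~\ref{sec:exactsetup}. Fix $Y$ and an $\ell$-witness $w$. Put $\kappa=12\Delta s$, and assume that $\kappa\leq1/2$. For $U\subseteq V$, let $\mu^U=\mu(\cdot\mid x_U=w_U)$, which is well defined because $\mu(w)>0$. A \emph{cluster} of a configuration $x$ is a connected component of the set $\{v:x_v\neq w_v\}$.

\begin{lemma}\label{lem:peierls}
Let $K$ be a connected set of size $k\geq\ell$, and let $D\subseteq K$. Then, for every $U\subseteq V$,
\[\mu^U(D\mbox{ is a union of clusters})\leq s^{16|D|-3k}.\]
\end{lemma}
\begin{proof}
Suppose that $\mu^U(x)>0$ and that $D$ is a union of clusters of $x$. Then $x$ differs from $w$ throughout $D$ and agrees with it on $\partial D$. Let $x'$ be obtained from $x$ by resetting $D$ to $w$. A clique that meets $D$ lies in $\bar D$, where $x'=w$. On every other clique, $x'=x$. So $x'$ is consistent with $Y$, and it still equals $w$ on $U$. The configurations $x$ that lead to a given $x'$ have total probability at most $\mu^U(x')\prod_{v\in D}r_v$. Summing over $x'$ bounds the probability in the lemma by $\prod_{v\in D}r_v\leq\theta^{|D|}R(K)$.

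Take a walk with $2k-1$ vertices whose vertex set is $K$, and cut it into pieces of at most $\ell$ vertices. This covers $K$ by at most $2k/\ell+1$ connected sets of size at most $\ell$. Since every $R_v\geq1$ and $w$ is an $\ell$-witness, $R(K)\leq s^{-(2k+\ell)}\leq s^{-3k}$.
\end{proof}

\begin{lemma}\label{lem:tails}
The following hold for every $U\subseteq V$.
\begin{enumerate}[(i)]
\item If $j\geq\ell$, then under $\mu^U$ a given vertex lies in a cluster of size greater than $j$ with probability at most $\kappa^j$.
\item If $W$ is connected and $L\geq\max\{\ell,|W|\}$, then $T^w_{W,L}(\mu^U)\leq2\kappa^L$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), apply Lemma~\ref{lem:peierls} with $K=D$. By Lemma~\ref{lem:count}, the probability is at most $\sum_{k>j}(\emm\Delta s^{13})^k\leq\kappa^j$.

For (ii), let $K\in\cK^*$, so that $L\leq|K|\leq2L$, and suppose that $B_K$ holds. Let $D$ be the union of the clusters that meet $K$. Let $K'=K\cup D$ and $k=|K'|$. Then $K'$ is connected, it contains $W$, and $k\geq L$. Moreover,
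\[|D|\geq L/2+(k-|K|)\geq k/4.\]
For each $k$ there are at most $(\emm\Delta)^k$ choices for $K'$, and at most $4^k$ choices for its subsets $K$ and $D$. By Lemma~\ref{lem:peierls}, each choice has probability at most $s^{4k-3k}$. Hence $T^w_{W,L}(\mu^U)\leq\sum_{k\geq L}(4\emm\Delta s)^k\leq2\kappa^L$.
\end{proof}

The \emph{outcome at $v$} of a configuration $x$ is the pair $(D,x_D)$, where $D$ is the cluster that contains $v$, or $D=\emptyset$ if $x_v=w_v$. Put $W(D)=\bar D\cup\{v\}$, which is a connected set. A given outcome occurs precisely when $x$ takes one particular value on $W(D)$.

\begin{lemma}\label{lem:cluster}
There are constants $A_1$ and $s_1>0$, depending only on $q$ and $\Delta$, such that the following holds for $s\leq s_1$. For all $U$ and $v$, the outcome at $v$ under $\mu^U$ can be sampled exactly in expected time $O(A_1^\ell)$.
\end{lemma}
\begin{proof}
List the outcomes in a fixed order in which $|D|$ is nondecreasing. Let $F_i$ be the total probability of the first $i$ outcomes. Let $\xi$ be uniform on $[0,1)$, with its bits generated on demand. We must find the first $i$ with $\xi<F_i$. We do this in rounds $j=\ell,\ell+1,\hdots$.

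Round $j$ considers the $M$ outcomes with $|D|\leq j$. By Lemma~\ref{lem:count}, $M\leq(\emm\Delta q)^j$. For each of them, apply Theorem~\ref{thm:marginal} to $\mu^U$, with reference $w$, with $W=W(D)$ and with $L=(\Delta+1)j\geq|W|$. By Lemma~\ref{lem:tails}(ii), this gives the probability of the outcome to within $4\kappa^j$. So we know $F_1,\hdots,F_M$ to within $\delta=4M\kappa^j$. Generate $\xi$ to within $\delta$ as well. If these approximations determine the first $i$ with $\xi<F_i$, return that outcome. The error bounds are deterministic, so the answer is always correct.

The round succeeds if $\xi<F_M$ and $|\xi-F_i|>4\delta$ for all $i\leq M$. By Lemma~\ref{lem:tails}(i), it therefore fails with probability at most
\[\kappa^j+8M\delta\leq33\big((\emm\Delta q)^2\kappa\big)^j.\]
Round $j$ takes time $O(A_1^j)$ for some $A_1=A_1(q,\Delta)\geq2$. Choose $s_1$ so that $A_1(\emm\Delta q)^2\kappa\leq1/2$ for $s\leq s_1$. Then the first round takes time $O(A_1^\ell)$, and all later rounds together take expected time $O(1)$.
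\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We reveal a sample $x\sim\mu$ in stages. Let $U$ be the set of revealed vertices, initially empty. We maintain the invariant that every vertex of $U$ with a neighbour outside $U$ has the same value as in $w$. By the Markov property, the conditional law of $x$ on $V\setminus U$ is then the marginal of $\mu^U$.

While $U\neq V$, choose $v\notin U$ and sample the outcome $(D,x_D)$ at $v$ under $\mu^U$, using Lemma~\ref{lem:cluster}. The set $D$ is disjoint from $U$. Assign the sampled values on $D$, assign the values of $w$ on the other vertices of $W(D)\setminus U$, and add $W(D)$ to $U$. All neighbours of $D$ are now revealed, so the invariant is preserved. There are at most $n$ stages, and each takes expected time $O(A_1^\ell)$.
\end{proof}

\section{Proof of the lower bound}\label{sec:hard}

We embed a worst-case instance at a random position in a larger graph. This makes its solutions sparse on average.

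\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We reduce from Exact Cover by 3-Sets, which is NP-complete even when each element lies in at most three sets \cite[Problem SP2]{GJ}. We may assume that each element lies in some set. Let $N=\lfloor\Delta/6\rfloor$. Then $N\geq\max\{2,\Delta/12\}$, so $N^{-2}\leq p$.

\smallskip
\noindent\emph{The constraints.} For each set $\sigma$, create a Boolean variable $g_\sigma$. For each element $u\in\sigma$, create a path of variables $g_\sigma=v_0,v_1,\hdots,v_{2N}$, with the constraints $v_i+v_{i+1}=1$. For each element $u$, add the constraint that the last variables of the paths for $u$ sum to $1$. The last variable of a path equals its first, so solutions correspond to exact covers.

Each $g_\sigma$ lies in three constraints, which we call the \emph{triple} of $\sigma$. Every other variable lies in two constraints. Each variable shares a constraint with at most three others. In a solution, no two variables of value $1$ share a constraint.

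\smallskip
\noindent\emph{The embedding.} Give each constraint a label in $\mathbb{Z}_N$, uniformly at random subject to the labels in each triple summing to zero. Independently, choose a uniform $z_\sigma\in\{1,\hdots,N\}$ for each $\sigma$. The \emph{height} of the variable $v_i$ on a path from $g_\sigma$ is $\max\{z_\sigma+1-i,0\}$. Thus $v_1$ has height $z_\sigma$ and $v_{2N}$ has height $0$. The \emph{location} of a variable consists of its name, its height, and the labels of its constraints.

Let $G$ be the graph whose vertices are all the possible locations. Two locations are adjacent if they belong to distinct variables that share a constraint, and they can occur together. This graph does not depend on the random choices, and it can be built in polynomial time. Fix a location of a variable $v$, and let $v'$ share a constraint with $v$. The label of that constraint is fixed, which leaves $N$ choices for the labels of $v'$. There are at most two choices for its height. So $G$ has maximum degree at most $6N\leq\Delta$.

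Define a spin system on $G$ by placing each variable at its random location, imposing the constraints, and forcing all other vertices to be $0$. Each constraint is supported on a clique of $G$. If an exact cover exists, then $\mu$ is uniform over the embedded solutions.

\smallskip
\noindent\emph{Sparsity.} Suppose that an exact cover exists. Fix a solution and a set $S$ of locations. We claim that the embedded solution equals $1$ throughout $S$ with probability at most $N^{-2|S|}$. We may assume that $S$ consists of locations of distinct variables of value $1$, since otherwise the probability is zero. No two of these variables share a constraint, so the event prescribes disjoint sets of labels for them.

A variable $g_\sigma$ prescribes its whole triple, which contributes a factor $N^{-2}$. Every other variable prescribes two labels. Any two labels of a triple are independent, so each of these labels contributes a factor $N^{-1}$, except when all three labels of a triple are prescribed in this way. In that case the three labels contribute only $N^{-2}$. However, $S$ then contains a location of a variable $v_1$ next to $g_\sigma$. This prescribes $z_\sigma$, which supplies the missing factor $N^{-1}$. The claim follows, and averaging over solutions shows that the system is $p$-sparse.

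\smallskip
Now run the assumed sampler on this system with $\eps=1/2$, stopping it at its time bound. Accept if its output satisfies all the constraints. If an exact cover exists, we accept with probability at least $1/2$. Otherwise we never accept. Hence $\mathrm{NP}=\mathrm{RP}$.
\end{proof}

\appendix

\section{Remaining proof for Section~\ref{sec:intro}}\label{sec:appendix}

\begin{proof}[Proof of Corollary~\ref{cor:decode}]
Suppose first that we have $m=\lceil64/\eps^2\rceil$ independent exact samples from $\mu_Y$. The decoder outputs a most frequent value $\hat c$ of $\lambda$ among them.

Fix $Y$. Let $a_c=\mu_Y(\lambda(x)=c)$, let $c^*$ maximise $a_c$, and put $f=1-a_{c^*}$. Given $Y$, the decoder is independent of $X$. So it fails with probability $f+\Ex[a_{c^*}-a_{\hat c}]$. We show that the second term is at most $\eps f$.

Suppose that $f\leq1/4$. If $\hat c\neq c^*$, then at least $m/2$ of the samples have a value other than $c^*$. By Chebyshev's inequality, this has probability at most $mf/(m/4)^2=16f/m\leq\eps f$.

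Suppose instead that $f>1/4$, and let $\hat a_c$ be the empirical frequency of $c$. Then $a_{c^*}-a_{\hat c}\leq2\max_c|\hat a_c-a_c|$. Also,
\[\Ex\max_c|\hat a_c-a_c|\leq\Big(\sum_c\mathrm{Var}(\hat a_c)\Big)^{1/2}\leq m^{-1/2}.\]
So the second term is at most $2m^{-1/2}\leq\eps/4\leq\eps f$.

Averaging over $Y$, the failure probability is at most $(1+\eps)P^*$. Together with Theorem~\ref{thm:main2}, this proves (ii).

For (i), apply the same argument with $\eps/2$ in place of $\eps$, and generate each of the $m$ samples using Theorem~\ref{thm:main1} with accuracy $\eps/(2m)$. This is permitted by Lemma~\ref{lem:planting}. The failure probability is then at most $(1+\eps/2)P^*+\eps/2\leq P^*+\eps$.
\end{proof}

\end{document}
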